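\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,hyperref}

\DeclareMathOperator{\diam}{diam}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\numberwithin{equation}{section}

\begin{document}

\title{A short proof of the traveling salesman upper bound in the Heisenberg group, including the endpoint}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Li and Schul proved that a bounded subset of the Heisenberg group lies on a rectifiable curve if its Jones $\beta$-numbers satisfy a summability condition with some power $r<4$. We give a short, self-contained proof of their theorem. The proof also works for $r=4$, a case they left open and for which they had shown the condition to be necessary.
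\end{abstract}

\maketitle

\section{Introduction}

Let $\H$ be the first Heisenberg group with its Carnot--Carath\'eodory metric, and write $B(x,t)$ for the closed ball with center $x$ and radius $t$. The flatness of a set $E\subseteq\H$ in a ball $B$ is measured by
\[
\beta_E(B)=\inf_L\ \sup_{p\in E\cap B}\frac{d(p,L)}{\diam(B)},
\]
where $L$ ranges over the horizontal lines, and $\beta_E(B)=0$ if $E$ misses $B$. Our purpose is to prove the following.

\begin{maintheorem}\label{t:main}
There is an absolute constant $C$ with the following property. Let $r\le 4$, and let $E\subseteq\H$ be a set for which the right side of \eqref{e:main} is finite. Then $E$ is contained in a rectifiable curve $\Gamma$ with
\begin{equation}\label{e:main}
\cH^1(\Gamma)\le C\left(\diam(E)+\int_\H\int_0^\infty\beta_E(B(x,t))^r\,\frac{dt}{t^4}\,d\cH^4(x)\right).
\end{equation}
\end{maintheorem}

For $r<4$, with a constant depending on $r$, this is the main theorem of Li and Schul \cite{LS16b}. They asked whether it holds for $r=4$. The question is recorded again in \cite{Li22}, and we know of no earlier answer. Its interest comes from their converse estimate, which we quote but do not use in the proof.

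\begin{maintheorem}[\cite{LS16a}]\label{t:converse}
Every rectifiable curve $\Gamma\subset\H$ satisfies, with an absolute constant $C$,
\[
\int_\H\int_0^\infty\beta_\Gamma(B(x,t))^4\,\frac{dt}{t^4}\,d\cH^4(x)\le C\cH^1(\Gamma).
\]
\end{maintheorem}

Together, the two theorems show that $E$ lies on a rectifiable curve if and only if the right side of \eqref{e:main} is finite for $r=4$. In Euclidean space the corresponding characterization has the power $2$ and is due to Jones \cite{Jon90} and Okikiolu \cite{Oki92}. Ferrari, Franchi and Pajot \cite{FFP07} proved \eqref{e:main} for $r=2$, and Juillet \cite{Jui10} showed that their condition is not necessary. Li \cite{Li22} obtained a characterization in every Carnot group by passing to larger, \emph{stratified} $\beta$-numbers. He also showed that in $\R^2\times\H$ no power above $2$ of the ordinary $\beta$-numbers gives a sufficient condition.

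The proof in \cite{LS16b} runs the farthest insertion algorithm of \cite{FFP07} and revises its case analysis. To pay for an insertion, it makes an iterated search for a smaller ball with a large $\beta$-number. Both the length of this search and the number of times a ball is used are controlled by means of $r<4$.

We use neither the algorithm nor the search. It suffices to treat a finite set $E$ and to bound the length $\ell(E)$ of its shortest spanning tree. Let $\cB(E)$ be the integral in \eqref{e:main} with $r=4$. We introduce a second multiscale integral $\Omega(E)$, which measures how far the metric on $E$ is locally from that of a line. We then prove, for all small $\epsilon>0$, that
\[
\Omega(E)\le C\epsilon^{-2}\cB(E)+C\epsilon\,\ell(E)
\qquad\text{and}\qquad
\ell(E)\le 3\diam(E)+C\,\Omega(E).
\]
The theorem follows by fixing $\epsilon$. The first inequality rests on the fact that the areas swept between three nearby points determine the heights of those points above an approximating line. This compares one scale with a single smaller scale, and after integration the smaller scale is absorbed. For the second inequality we cover $E$ as cheaply as possible by a connected family of small sets, and cut each set in two.

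Several ingredients come from earlier work. The use of trapezoid areas in Lemma \ref{l:line} is from \cite{LS16b}, as is the idea of charging the places where $E$ has gaps to the length being estimated. The integral $\Omega(E)$ plays the part of Li's stratified integral \cite{Li22}, and measuring flatness by the distortion of a projection goes back at least to F\"assler and Violo \cite{FV}. The middle-third cut in Lemma \ref{l:cut}, with a reduced weight on the connecting segments, is taken from the proof of Jones's theorem by Bishop and Peres \cite[Section 10.5]{BP17}; see also \cite{AGN26}. They control the overlap of the pieces through areas of convex hulls. We control it by minimality, adapting the usual argument for the upper regularity of shortest connected sets (see, for example, \cite{FV}).

Section \ref{s:prelim} fixes notation. Section \ref{s:lemmas} contains two lemmas on points near a horizontal line, from which the first inequality is derived in Section \ref{s:prop}. In Section \ref{s:construction} we prove the second inequality and Theorem \ref{t:main}.

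\section{Preliminaries}\label{s:prelim}

We realize $\H$ as $\R^3$ with the product
\[
p\cdot q=\bigl(p_1+q_1,\ p_2+q_2,\ p_3+q_3+2(p_1q_2-q_1p_2)\bigr).
\]
Put $\pi(p)=(p_1,p_2)$, and let
\[
A(p,q)=q_3-p_3-2(p_1q_2-q_1p_2)
\]
be the third coordinate of $p^{-1}q$. From now on $d$ is the Kor\'anyi metric \cite{Cyg81}, given by
\begin{equation}\label{e:metric}
d(p,q)^4=|\pi(p)-\pi(q)|^4+A(p,q)^2 .
\end{equation}
It is bi-Lipschitz equivalent to the Carnot--Carath\'eodory metric, which is geodesic (see \cite{Mon02}). Passing from one metric to the other changes both sides of \eqref{e:main} for $r=4$ by bounded factors, after a rescaling of $t$. Closed balls are compact. The measure $\cH^4$ is a constant multiple of Lebesgue measure. We write $dx$ for the multiple that gives $B(x,t)$ measure $t^4$.

Left translations and rotations about the third axis preserve $A$ and $d$, and induce rigid motions of the plane $\pi(\H)$. The \emph{horizontal lines} are the images of the first axis under compositions of these maps. Each is isometric to $\R$, and one passes through every point. Hence $\diam B(x,t)=2t$ and $\beta_E\le\frac12$. In particular $\beta_E^4\le\beta_E^r$, so it is enough to prove Theorem \ref{t:main} for $r=4$.

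For a nonempty finite set $K\subset\H$ define
\[
\omega(K)=\min_{v\in\R^2,\ |v|=1}\ \max_{p,q\in K}\Bigl(d(p,q)^4-\langle\pi(p)-\pi(q),v\rangle^4\Bigr)^{1/2},
\]
and let $\omega(\emptyset)=0$. This quantity increases with $K$ and is invariant under the maps above. By \eqref{e:metric},
\begin{equation}\label{e:A-omega}
|A(p,q)|\le\omega(K)\le\diam(K)^2\qquad\text{for all }p,q\in K.
\end{equation}

\emph{Until the proof of Theorem \ref{t:main} at the end of the paper, $E$ is a finite set with at least two points.} Give each edge $\{p,q\}$ of the complete graph on $E$ the length $d(p,q)$. Fix a spanning tree $T$ of least total length, and call this length $\ell(E)$. We abbreviate $\beta(x,t)=\beta_E(B(x,t))$ and $\omega(x,t)=\omega(E\cap B(x,t))$, and set
\[
\cB(E)=\int_0^\infty\int_\H\beta(x,t)^4\,dx\,\frac{dt}{t^4},
\qquad
\Omega(E)=\int_0^\infty\int_\H\omega(x,t)^2\,dx\,\frac{dt}{t^8}.
\]
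Note that $\Omega(E)<\infty$. Indeed, the inner integral vanishes for small $t$, and by \eqref{e:A-omega} it is always at most $\#E\cdot\diam(E)^4\,t^4$.

The letter $C$ denotes absolute constants, which may change from line to line.

\section{Lemmas: Points near a horizontal line}\label{s:lemmas}

The first lemma is a computation in coordinates.

\begin{lemma}\label{l:line}
Let $L$ be the first axis. If $p$ and $q$ lie within distance $b$ of $L$, then $|p_2|\le b$ and
\begin{gather}
d(p,q)\le|p_1-q_1|+4b,\label{e:along}\\
\bigl|A(p,q)-2(q_1-p_1)(p_2+q_2)\bigr|\le4b^2.\label{e:trapezoid}
\end{gather}
If $K$ is a nonempty finite set of such points, $\diam(K)\le2t$, and $h=\max_{p\in K}|p_2|$, then
\begin{equation}\label{e:omega-h}
\omega(K)\le4b^2+14th.
\end{equation}
\end{lemma}

\begin{proof}
Choose $\bar p=(\bar p_1,0,0)$ with $d(\bar p,p)\le b$, and choose $\bar q$ likewise. By \eqref{e:metric},
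\[
(p_1-\bar p_1)^2+p_2^2\le b^2\qquad\text{and}\qquad|p_3-2\bar p_1p_2|\le b^2.
\]
So $|p_2|\le b$ and $d(p,q)\le|\bar p_1-\bar q_1|+2b\le|p_1-q_1|+4b$. Moreover, $u(p)=p_3-2p_1p_2$ satisfies
\[
|u(p)|\le b^2+2|p_1-\bar p_1||p_2|\le2b^2.
\]
Now \eqref{e:trapezoid} follows from the identity $A(p,q)=u(q)-u(p)+2(q_1-p_1)(p_2+q_2)$.

For \eqref{e:omega-h} take $v=(1,0)$. If $p,q\in K$, then $|A(p,q)|\le4b^2+8th$ by \eqref{e:trapezoid}, and so
\begin{align*}
d(p,q)^4-(p_1-q_1)^4&=(p_2-q_2)^2\bigl(2(p_1-q_1)^2+(p_2-q_2)^2\bigr)+A(p,q)^2\\
&\le32t^2h^2+(4b^2+8th)^2\le(4b^2+14th)^2.\qedhere
\end{align*}
\end{proof}

The bound $h\le b$ alone controls $\omega$ by the first power of $\beta$. The next lemma obtains the second power away from long edges of $T$, at the price of a term at a smaller scale. For $0<\epsilon\le\frac14$ and $t>0$, let $Z_t$ be the set of $x\in\H$ such that $B(x,2t)$ contains an endpoint of an edge of $T$ longer than $\epsilon t$.

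\begin{lemma}\label{l:three}
Suppose that $E$ meets $B(x,t)$. Then
\begin{equation}\label{e:crude}
\omega(x,t)\le Ct^2\beta(x,2t).
\end{equation}
If in addition $x\notin Z_t$, then there is $p\in E\cap B(x,t)$ such that
\begin{equation}\label{e:fine}
\omega(x,t)\le\frac C\epsilon\Bigl(t^2\beta(x,2t)^2+\omega(p,4\epsilon t)\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
The infimum defining $\beta(x,2t)$ is attained, because the horizontal lines meeting a given closed ball form a compact family. We may assume that it is attained by the first axis $L$. Thus every point of $E\cap B(x,2t)$ is within $b=4t\beta(x,2t)\le2t$ of $L$. Let $K=E\cap B(x,t)$, and choose $p\in K$ for which $h=|p_2|$ is largest. Since $h\le b$, \eqref{e:omega-h} gives $\omega(K)\le22tb$. This is \eqref{e:crude}.

Now let $x\notin Z_t$, and write $s=\epsilon t$ and $w=\omega(p,4s)$. If $K\subseteq B(p,4s)$, then $\omega(K)\le w$ and \eqref{e:fine} holds. Assume therefore that $K\not\subseteq B(p,4s)$. By \eqref{e:omega-h}, it is enough to show that
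\begin{equation}\label{e:height}
h\le8(b^2+w)/s.
\end{equation}
If $b>s/8$, this follows from $h\le b$. So suppose that $b\le s/8$.

Follow a path in $T$ from $p$ to a point outside $B(p,4s)$. Let $q$ be its first vertex outside $B(p,s)$, and let $q'$ be its first vertex outside $B(p,3s)$. Since $B(p,4s)\subseteq B(x,2t)$ and $x\notin Z_t$, every step that starts in $B(p,4s)$ has length at most $s$. Hence
\[
s<d(p,q)\le2s\qquad\text{and}\qquad3s<d(p,q')\le4s.
\]
The points $p,q,q'$ thus lie in $E\cap B(p,4s)$, and their mutual distances exceed $s$. By \eqref{e:along}, their first coordinates differ pairwise by at least $s/2$. By \eqref{e:trapezoid} and \eqref{e:A-omega}, each of
\[
|p_2+q_2|,\qquad|p_2+q'_2|,\qquad|q_2+q'_2|
\]
is then at most $(w+4b^2)/s$. Finally,
\[
2p_2=(p_2+q_2)+(p_2+q'_2)-(q_2+q'_2),
\]
so $h\le\frac32(w+4b^2)/s$. This proves \eqref{e:height}.
\end{proof}

\section{Main proposition}\label{s:prop}

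\begin{proposition}\label{p:main}
There is an absolute constant $\epsilon_0>0$ such that, for $0<\epsilon\le\epsilon_0$,
\[
\Omega(E)\le C\epsilon^{-2}\cB(E)+C\epsilon\,\ell(E).
\]
\end{proposition}

\begin{proof}
Let $0<\epsilon\le\frac14$. We claim that for all $x$ and $t$,
\begin{equation}\label{e:pointwise}
\frac{\omega(x,t)^2}{t^8}\le\frac{C\beta(x,2t)^4}{\epsilon^2t^4}+\frac{C\epsilon^2}{t^4}\mathbf 1_{Z_t}(x)+\frac{C}{\epsilon^6t^{12}}\int_{B(x,2t)}\omega(y,5\epsilon t)^2\,dy.
\end{equation}
We may assume that $E$ meets $B(x,t)$. If $x\in Z_t$, square \eqref{e:crude} and use $\beta^2\le\epsilon^{-2}\beta^4+\epsilon^2$. If $x\notin Z_t$, square \eqref{e:fine}. For every $y\in B(p,\epsilon t)\subseteq B(x,2t)$ we have $\omega(p,4\epsilon t)\le\omega(y,5\epsilon t)$, so averaging over these $y$ gives
\[
\omega(p,4\epsilon t)^2\le(\epsilon t)^{-4}\int_{B(x,2t)}\omega(y,5\epsilon t)^2\,dy.
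\]
This proves the claim.

Integrate \eqref{e:pointwise} with respect to $dx\,dt$. The first term contributes $C\epsilon^{-2}\cB(E)$. For the second, let $n(s)$ be the number of edges of $T$ longer than $s$, so that $\int_0^\infty n(s)\,ds=\ell(E)$. The set $Z_t$ is a union of at most $2n(\epsilon t)$ balls of radius $2t$. The second term therefore contributes at most
\[
C\epsilon^2\int_0^\infty n(\epsilon t)\,dt=C\epsilon\,\ell(E).
\]
By Fubini's theorem and the substitution $\tau=5\epsilon t$, the third term contributes
\[
\frac C{\epsilon^6}\int_0^\infty\int_\H\omega(y,5\epsilon t)^2\,dy\,\frac{dt}{t^8}=\frac{C(5\epsilon)^7}{\epsilon^6}\,\Omega(E).
\]
Altogether,
\[
\Omega(E)\le C\epsilon^{-2}\cB(E)+C\epsilon\,\ell(E)+C\epsilon\,\Omega(E).
\]
Since $\Omega(E)$ is finite, the last term can be absorbed once $C\epsilon\le\frac12$.
\end{proof}

\section{The construction and its length}\label{s:construction}

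A \emph{$t$-network} consists of some subsets of $E$ of diameter at most $t$, called \emph{blocks}, and some pairs of points of $E$, called \emph{links}. There is no restriction on the length of a link. The network \emph{joins} a set $F\subseteq E$ if any two points of $F$ are the ends of a finite sequence in which consecutive points share a block or form a link. Its \emph{cost} is
\[
\sum_{\text{blocks }K}\diam(K)+\frac13\sum_{\text{links }\{p,q\}}d(p,q).
\]
Let $c_t(F)$ be the least cost of a $t$-network joining $F$. The minimum exists because $E$ is finite. We use three simple facts.

\begin{itemize}
\item[(N1)] If $t\ge\diam(E)$, then $c_t(E)\le\diam(E)$, since $E$ is itself a block. If $t$ is smaller than every distance between distinct points of $E$, then blocks are single points and $c_t(E)=\ell(E)/3$.
\item[(N2)] A network that joins $E$ still does so if we delete some blocks contained in $F$ and add a network joining $F$.
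\item[(N3)] If $\diam(F)\le4t$, then $c_t(F)\le Ct$. To see this, take a maximal set $Y\subseteq F$ with mutual distances greater than $t/2$. Comparing volumes gives $\#Y\le20^4$. Use the blocks $F\cap B(y,t/2)$ for $y\in Y$, and link one point of $Y$ to all the others.
\end{itemize}

The following lemma bounds the price of cutting one block.

\begin{lemma}\label{l:cut}
If $K\subseteq E$ and $\frac34t<\diam(K)\le t$, then
\[
c_{3t/4}(K)\le\diam(K)+Ct^{-3}\omega(K)^2.
\]
\end{lemma}

\begin{proof}
Put $D=\diam(K)$ and $\sigma=7D^{-3}\omega(K)^2$. If $\sigma>D/12$, then (N3) gives $c_{3t/4}(K)\le Ct\le C\sigma$, and we are done. Suppose that $\sigma\le D/12$.

Let $v$ realize $\omega(K)$, and let $\xi(p)$ be $\langle\pi(p),v\rangle$ plus a constant chosen so that $\xi(K)\subseteq[0,D]$. If $K'\subseteq K$ and $\xi(K')$ lies in an interval of length $a\in[D/3,2D/3]$, then
\[
\diam(K')\le\bigl(a^4+\omega(K)^2\bigr)^{1/4}\le a+\frac{\omega(K)^2}{4a^3}\le a+\sigma\le\frac34t.
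\]
In particular, $K'$ may be used as a block of a $\frac34t$-network.

If some $p\in K$ has $\xi(p)\in[D/3,2D/3]$, take the blocks $K\cap\{\xi\le\xi(p)\}$ and $K\cap\{\xi\ge\xi(p)\}$. They share the point $p$, so they join $K$. Their cost is at most
\[
(\xi(p)+\sigma)+(D-\xi(p)+\sigma)=D+2\sigma.
\]
If there is no such point, take the blocks $K\cap\{\xi<D/3\}$ and $K\cap\{\xi>2D/3\}$, with one link between them if both are nonempty. The link has length at most $D$, so the cost is at most $2(D/3+\sigma)+D/3=D+2\sigma$.
\end{proof}

\begin{proposition}\label{p:length}
We have $\ell(E)\le3\diam(E)+C\,\Omega(E)$.
\end{proposition}

\begin{proof}
Fix $t>0$ and a cheapest $t$-network joining $E$. Let $\cK$ be the family of its blocks of diameter greater than $\frac34t$.

Suppose that a ball $B(x,2t)$ contains $m$ members of $\cK$. By (N2) and (N3), we may delete them and add a $t$-network that joins $E\cap B(x,2t)$ and costs at most $Ct$. The total cost cannot decrease, so $\frac34tm\le Ct$. Thus $m\le C$. On the other hand, for each $K\in\cK$ the set of $x$ with $K\subseteq B(x,2t)$ contains a ball of radius $t$, and $\omega(K)\le\omega(x,2t)$ for all such $x$. Therefore
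\[
t^4\sum_{K\in\cK}\omega(K)^2\le\int_\H\#\{K\in\cK:K\subseteq B(x,2t)\}\,\omega(x,2t)^2\,dx\le C\int_\H\omega(x,2t)^2\,dx.
\]

Now replace every $K\in\cK$ by a cheapest $\frac34t$-network joining $K$. By (N2), the result is a $\frac34t$-network joining $E$. Lemma \ref{l:cut} gives
\[
c_{3t/4}(E)-c_t(E)\le\frac C{t^3}\sum_{K\in\cK}\omega(K)^2\le\frac C{t^7}\int_\H\omega(x,2t)^2\,dx\le C\int_{2t}^{8t/3}\int_\H\omega(x,\tau)^2\,dx\,\frac{d\tau}{\tau^8},
\]
where the last step uses that $\omega(x,\tau)$ is nondecreasing in $\tau$. Sum this over $t=(3/4)^k$, $k\in\mathbb Z$. The intervals $(2t,8t/3)$ are disjoint, so the right sides add up to at most $C\,\Omega(E)$. The left sides telescope, and by (N1) their sum is at least $\ell(E)/3-\diam(E)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Recall that we may take $r=4$. For finite $E$, Propositions \ref{p:main} and \ref{p:length} give
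\[
\ell(E)\le3\diam(E)+C\epsilon^{-2}\cB(E)+C\epsilon\,\ell(E).
\]
Fixing an absolute constant $\epsilon\le\epsilon_0$ with $C\epsilon\le\frac12$, we obtain
\begin{equation}\label{e:finite}
\ell(E)\le C\bigl(\diam(E)+\cB(E)\bigr).
\end{equation}

Now let $E$ be any set with at least two points for which $M=\diam(E)+\cB(E)$ is finite. Choose finite sets $E_1\subseteq E_2\subseteq\dots\subseteq E$ whose union is dense in $E$. Since $\beta_{E_n}\le\beta_E$, \eqref{e:finite} gives $\ell(E_n)\le CM$. Walk around a shortest spanning tree of $E_n$, crossing each edge twice along a Carnot--Carath\'eodory geodesic. At constant speed, this walk is a $CM$-Lipschitz map $\gamma_n:[0,1]\to\H$ whose image contains $E_n$.

The images of all the $\gamma_n$ lie in one closed ball. By the Arzel\`a--Ascoli theorem, a subsequence converges uniformly to a $CM$-Lipschitz map $\gamma$. Its image $\Gamma$ is compact and contains every $E_n$, so it contains $E$. Finally, $\cH^1(\Gamma)\le CM$.
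\end{proof}

\end{document}
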